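\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Es}{\mathcal E}
\newcommand{\Fs}{\mathcal F}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\Ws}{\mathcal W}
\newcommand{\Ec}{\mathrm E^c}
\newcommand{\one}{\mathbf 1}
\newcommand{\tsub}{\,\tilde\subseteq\,}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\weak}{\rightharpoonup}

\title[Size effects in linearized elasticity]{Size effects and quasistatic crack growth in linearized elasticity in every dimension}
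\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider discrete in time evolutions of cohesive fractures in a geometrically linear elastic body of dimension $N\ge2$. When the body becomes large and the time step vanishes, the rescaled evolutions converge, up to a subsequence, to a quasistatic evolution for Griffith's energy. This removes the restriction to antiplanar shear from a theorem of Giacomini. As a special case we obtain the existence of Francfort--Marigo evolutions in linearized elasticity in every dimension, with no assumption on the geometry of the cracks. The main tool is a separation theorem which replaces the coarea formula when only the symmetrized gradient is controlled.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Specimens of the same shape and material need not break in the same way: the larger ones are the more brittle. Giacomini \cite{G} derived this {\it size effect} within the variational theory of Francfort and Marigo \cite{FM} for antiplanar shear, where the displacement is a scalar. Here we derive it for vector valued displacements in any dimension, and in particular for three-dimensional bodies.

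Let $\Om\subseteq\R^N$ be a bounded Lipschitz open set. In the brittle model, a crack $K$ and a displacement $v:\Om\to\R^N$ which jumps only on $K$ have the energy
\begin{equation}\label{griffith}
\int_\Om Q(e(v))\,dx+\hn(K),
\end{equation}
where $e(v)$ is the symmetrized gradient and $Q$ is a positive definite quadratic form. In a cohesive model of Barenblatt's type \cite{Ba}, a crack is paid for according to its opening. As in \cite{G}, irreversibility is encoded by the largest opening $\psi$ reached in the past. This leads to
\begin{equation}\label{cohesive}
\int Q(e(u))\,dx+\int\varphi(|[u]|\lor\psi)\,d\hn,
\end{equation}
where $[u]$ is the jump of $u$ and $\varphi$ increases from $0$ to $1$. We also admit bulk densities with linear growth and a Cantor term, such as those produced by relaxation in \cite{G}. Minimizing step by step in the dilated body $h\Om$, under the boundary displacement $\sqrt h\,g(t,x/h)$, gives a discrete in time evolution $(u_h(t),\psi_h(t))$ with total energy $\Es_h(t)$. The question is whether it approaches an evolution for \eqref{griffith} as $h\to+\infty$.

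Let us review what is known. Brittle evolutions were first constructed in the plane, for cracks with a bounded number of components, by Dal Maso and Toader \cite{DT} (antiplanar shear) and by Chambolle \cite{Ch} (plane elasticity). Francfort and Larsen \cite{FL} treated antiplanar shear with arbitrary cracks by means of their Transfer of Jump Lemma, which was carried over to nonlinear elasticity in \cite{DFT}. That lemma, like its cohesive version in \cite{G}, rests on the coarea formula, and so needs a bound on the full gradient.

For \eqref{griffith}, the static problem was solved in every dimension by Chambolle and Crismale \cite{CC2}, in Dal Maso's space $GSBD$ \cite{DM}. Evolutions with arbitrary cracks were obtained for $N=2$ by Friedrich and Solombrino \cite{FS}; see also \cite{FSS} for their derivation from a nonlinear model, again for $N=2$. The restriction comes from Friedrich's planar piecewise Korn inequality \cite{Fr}. The extension to $N\ge3$ is conjectured in the introduction of \cite{FS}, and to our knowledge it has remained open. Thus for $N=3$ even the existence of the expected limit has to be proved. On the cohesive side, Crismale and Friedrich \cite{CF} have recently constructed continuous in time evolutions for a model of cohesive type; we stay with the discrete in time setting of \cite{G}.

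We prove the following result, stated in full as Theorem \ref{main}.

\begin{theorem}\label{mainintr}
Let $N\ge2$, let the time step vanish as $h\to+\infty$, and set $v_h(t,x):=h^{-1/2}u_h(t,hx)$. There are a subsequence and a quasistatic evolution of brittle fractures $t\mapsto(v(t),K(t))$ for \eqref{griffith} such that, for every $t$,
\[
e(v_h(t))\to e(v(t))\quad\text{strongly in }L^1,\qquad
h^{1-N}\Es_h(t)\to\int_\Om Q(e(v(t)))\,dx+\hn(K(t)).
\]
The bulk and the surface energies converge separately.
\end{theorem}

The datum $g$ need not be bounded, and $\varphi$ need not be concave or continuous. The choice $\varphi=\one_{]0,+\infty[}$ is allowed, and gives the convergence of the scheme of \cite{FM} in every dimension (Corollary \ref{exist}).

The new ingredient is the next statement. It says that the region where a displacement is small can be separated from the region where it is very large by a surface lying almost entirely in the well opened part of the crack. Here $B_1$ is the unit ball and $\Ec u$ is the Cantor part of the strain.

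\begin{theorem}\label{sep}
For every $N\ge2$, $M\ge1$ and $\theta>0$ there is $R=R(N,M,\theta)>1$ with the following property. If $u\in BD(B_1)\cup GSBD^2(B_1)$ and
\[
\int_{B_1}|e(u)|\,dx+|\Ec u|(B_1)+\int_{J_u}|[u]|\wedge1\,d\hn\le M,
\]
then there is a set $E\subseteq B_1$ of finite perimeter such that
\[
\hn\big(B_1\cap\partial^*E\setminus\{|[u]|\ge1\}\big)\le\theta,\qquad
\big|\{|u|\le1\}\setminus E\big|+\big|\{|u|\ge R\}\cap E\big|\le\theta.
\]
\end{theorem}

The jump set is not assumed to be small, or even of finite measure, and the strain is only bounded as a measure. The cohesive problem requires this generality, which is not covered by \cite{Fr,FS} even when $N=2$.

To prove Theorem \ref{sep} we do not estimate $\nabla u$. We estimate instead the gradient of a regularization of $\log(1+|u|)$. For a rigid motion $a$, the function $|\nabla a|/(1+|a|)$ is controlled by the inverse of the distance from a subspace of codimension two. Its integral over a ball of radius $r$ is therefore at most $Cr^{N-1}$, however large the rotation is. We approximate $u$ by rigid motions on Whitney cubes adapted to the crack, and compare each cube with a larger one along straight segments. The main point (Lemma \ref{link}) is that the segments can be chosen with bounded overlap over all scales together. The coarea formula is then applied to the logarithm, and gains a factor $1/\log R$.

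Section \ref{prel} fixes the notation and states the results that we quote. The discrete evolutions are defined in Section \ref{discr}. The main results are stated in Section \ref{mainsec} and proved in Section \ref{proofsec}. That proof uses Theorem \ref{sep}, proved in Section \ref{sepsec}, and a compactness and a density result, proved in Section \ref{auxsec}. The last two sections do not depend on Sections \ref{discr}--\ref{proofsec}.

\section{Preliminaries}\label{prel}

{\bf Basic notation.}
Throughout, $N\ge2$ and
\begin{itemize}
\item[-] $\Om\subseteq\R^N$ is a bounded Lipschitz open set, $\partial_D\Om$ is a Borel subset of $\partial\Om$, and $\partial_N\Om:=\partial\Om\setminus\partial_D\Om$;
\item[-] $Q(\zeta)=\mathbb C\zeta:\zeta$ is a positive definite quadratic form on symmetric matrices, with $\mathbb C$ symmetric;
\item[-] $A\tsub B$ means $\hn(A\setminus B)=0$; a Borel set is {\it rectifiable} if it is contained, in this sense, in countably many $C^1$ hypersurfaces;
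\item[-] $|E|$, $\partial^*E$ and $E^{(1)}$ are the Lebesgue measure, the reduced boundary and the set of points of density one of $E$;
\item[-] $\Pi(x,\nu):=\{y:(y-x)\cdot\nu>0\}$, and $\Sp$ carries the uniform probability measure;
\item[-] a {\it rigid motion} is an affine map with skew-symmetric gradient;
\item[-] $\|\cdot\|$ is the $L^2$ norm, $\|a\|_B:=\sup_B|a|$, and $\lor$, $\wedge$ denote maximum and minimum.
\end{itemize}
For $BV$, $SBV$ and sets of finite perimeter see \cite{AFP}. By \cite[Theorem 2.56]{AFP}, if a finite measure $\mu$ satisfies $\limsup_{r\to0}\mu(\overline B(x,r))/(\omega_{N-1}r^{N-1})\ge c$ at all points of a Borel set $S$, then
\begin{equation}\label{dens}
\mu\ge c\,\hn\res S.
\end{equation}
In particular this upper density is finite $\hn$-almost everywhere.

\medskip
{\bf Functions of bounded deformation.}
We refer to \cite{ACD} for $BD$ and $SBD$, and to \cite{DM} for $GSBD$. The space $GSBD^2$ consists of the $u\in GSBD$ with $e(u)\in L^2$ and $\hn(J_u)<+\infty$, where $J_u$ is the jump set. The space $SBV^2$ is defined in the same way, with $\nabla u$ in place of $e(u)$. We put
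\[
X(U):=BD(U)\cup GSBD^2(U),\qquad
\mu_u:=|e(u)|\,dx+|\Ec u|+(|[u]|\wedge1)\,\hn\res J_u,
\]
where $\Ec u=0$ for $u\in GSBD^2$, and $[u]=0$ outside $J_u$. We also put
\[
\Zs:=\{z\in SBV^2(\R^N;\R^N):z=0\text{ a.e. outside }\Om\}.
\]

We use the following facts from \cite{ACD,DM}. If $u\in X(U)$, then $J_u$ is rectifiable, $u$ has finite one-sided approximate limits $\hn$-a.e.\ on rectifiable sets and on Lipschitz boundaries, and $|\Ec u|$ vanishes on sets of finite $\hn$ measure. For every $\xi\in\Sp$ and almost every line $\ell$ parallel to $\xi$, the restriction of $u\cdot\xi$ to $\ell\cap U$ is locally $BV$. Its approximate derivative is $e(u)\xi\cdot\xi$, and its jumps lie in $J_u$ and have size $|[u]\cdot\xi|$. The variations of the Cantor parts integrate over $\ell$ to $|\Ec u\,\xi\cdot\xi|$. Extension by zero from $\Om$ to $\R^N$ preserves both $BD$ and $GSBD^2$.

We also need three results on $GSBD^2$. They are, in this order, \cite[Theorem 1.1]{CC2}, \cite[Theorem 1.1]{CC1} and the main theorem of \cite{CCS}, for the exponent $2$.

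\begin{theorem}\label{quoted}
Let $U\subseteq\R^N$ be a bounded connected Lipschitz open set.
\begin{itemize}
\item[(a)] Let $u_k\in GSBD^2(U)$, with $\|e(u_k)\|+\hn(J_{u_k})$ bounded. There are a subsequence, a set $A$ of finite perimeter and $u\in GSBD^2(U)$ vanishing on $A$ such that $u_k\to u$ a.e.\ in $U\setminus A$ and $|u_k|\to+\infty$ a.e.\ in $A$.
\item[(b)] For every $u\in GSBD^2(U)$ there are $u_k\in SBV^2(U;\R^N)$ such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^2$ and $\hn(J_{u_k}\triangle J_u)\to0$.
\item[(c)] For every $u\in GSBD^2(U)$ there are a set $\omega\subseteq U$ of finite perimeter and $y\in H^1(U;\R^N)$ such that $y=u$ in $U\setminus\omega$, $\|e(y)\|\le C_U\|e(u)\|$ and $|\omega|+\hn(\partial^*\omega)\le C_U\hn(J_u)$.
\end{itemize}
\end{theorem}

{\bf Quasistatic evolution of brittle fractures.}
We fix $g\in AC([0,T];H^1(\Om;\R^N))$ and a rectifiable set $\bar\Gamma\subseteq\Om\cup\partial_D\Om$ with $\hn(\bar\Gamma)<+\infty$. We write $J^{g(t)}_v$ for the union of $J_v$ with the part of $\partial_D\Om$ where the traces of $v$ and $g(t)$ differ. The following is the notion of evolution of \cite{FL,FS}.

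\begin{definition}\label{qse}
A {\it quasistatic evolution of brittle fractures} relative to $\bar\Gamma$ and $g$ is a family $(v(t),K(t))$, $t\in[0,T]$, with $v(t)\in GSBD^2(\Om)$, $K(t)\tsub\Om\cup\partial_D\Om$ rectifiable and $J^{g(t)}_{v(t)}\tsub K(t)$, such that:
\begin{itemize}
\item[(a)] $\bar\Gamma\tsub K(s)\tsub K(t)$ for $s\le t$;
\item[(b)] $v(0)$ minimizes $\int_\Om Q(e(v))\,dx+\hn(J_v^{g(0)}\cup\bar\Gamma)$ in $GSBD^2(\Om)$, and $K(0)=J^{g(0)}_{v(0)}\cup\bar\Gamma$ up to an $\hn$-null set;
\item[(c)] for every $t$, $v(t)$ minimizes $\int_\Om Q(e(v))\,dx+\hn(J_v^{g(t)}\setminus K(t))$ in $GSBD^2(\Om)$;
\item[(d)] for every $t$, the energy $\Es(t):=\int_\Om Q(e(v(t)))\,dx+\hn(K(t))$ satisfies
\[
\Es(t)=\Es(0)+2\int_0^t\!\!\int_\Om\mathbb Ce(v(\tau)):e(\dot g(\tau))\,dx\,d\tau.
\]
\end{itemize}
\end{definition}

\section{Discrete in time evolution of cohesive fractures}\label{discr}

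The material is described by two functions $f$ and $\varphi$, on which we assume:
\begin{itemize}
\item[(H1)] $f$ is a convex function on symmetric matrices, $Df$ is Lipschitz, and $f(\zeta)=Q(\zeta)+o(|\zeta|^2)$ as $\zeta\to0$;
\item[(H2)] $\varphi:[0,+\infty[\,\to[0,1]$ is nondecreasing, $\varphi(0)=0$, $\liminf_{s\to0^+}\varphi(s)/s>0$, and $\varphi(s)\to1$ as $s\to+\infty$.
\end{itemize}
For instance $f$ may be $Q$ itself. It may also be the infimal convolution of $Q$ with a norm, which is the analogue of the relaxed density of \cite{G}. We denote by $f^\infty$ the recession function of $f$, possibly infinite. For some $c>0$ we have $f^\infty(\zeta)\ge c|\zeta|$ and $\varphi(s)\ge c(s\wedge1)$.

Let $h\ge1$ run through a sequence tending to $+\infty$. Set $\Om_h:=h\Om$, $\partial_D\Om_h:=h\partial_D\Om$ and $g_h(t,x):=\sqrt h\,g(t,x/h)$. The initial opening is a Borel function $\bar\psi_h\ge0$, vanishing outside $h\bar\Gamma$, such that
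\begin{equation}\label{init}
\varphi(\bar\psi_h(hx))\to1\qquad\text{for $\hn$-a.e. }x\in\bar\Gamma.
\end{equation}
This holds if the opening scales like the displacements, that is if $\bar\psi_h(hx)=\sqrt h\,\bar\gamma(x)$ with $\bar\gamma>0$ on $\bar\Gamma$. For $u\in X(\Om_h)$ let
\[
\Es_h(t,u,\psi):=\int_{\Om_h}f(e(u))\,dx+f^\infty(\Ec u)(\Om_h)
+\int_{\Om_h\cup\partial_D\Om_h}\varphi(|[u]|\lor\psi)\,d\hn.
\]
Here $[u]:=u-g_h(t)$ on $\partial_D\Om_h$, and $f^\infty(\Ec u):=f^\infty(d\Ec u/d|\Ec u|)\,|\Ec u|$.

Let $\mathcal Y$ be any one of the spaces $SBD$, $BD$, $GSBD^2$. Take subdivisions $0=t_0^h<\dots<t^h_{n_h}=T$ with mesh tending to zero, and tolerances $\eps_i^h\ge0$ with $\eps_h:=\sum_i\eps_i^h\to0$. A {\it discrete in time evolution} is a family $u_i^h\in\mathcal Y(\Om_h)$ such that
\begin{equation}\label{scheme}
\Es_h(t_i^h,u_i^h,\psi^h_{i-1})\le\inf_{u\in\mathcal Y(\Om_h)}\Es_h(t_i^h,u,\psi_{i-1}^h)+h^{N-1}\eps_i^h,
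\end{equation}
where $\psi^h_{-1}:=\bar\psi_h$ and $\psi_i^h:=\psi_{i-1}^h\lor|[u_i^h]|$. The competitor $g_h(t_i^h)$ shows inductively that the infima are finite. Hence discrete evolutions exist whenever the tolerances are positive. Exact minimizers, when there are any, are included.

For $t_i^h\le t<t_{i+1}^h$, and for $t=T$ if $i=n_h$, we set
\[
u_h(t):=u_i^h,\quad\psi_h(t):=\psi_i^h,\quad g^h(t):=g(t_i^h),\quad\Es_h(t):=\Es_h(t_i^h,u_i^h,\psi^h_{i-1}).
\]
We return to the fixed domain by putting
\[
v_h(t,x):=h^{-1/2}u_h(t,hx),\qquad f_h(\zeta):=hf(\zeta/\sqrt h),\qquad w_h(t):=(v_h(t)-g^h(t))\one_\Om.
\]
It is convenient to regard $\partial_N\Om$ as a crack which has already been paid for. So we define
\[
\rho_h(t,x):=\begin{cases}\varphi(\psi_h(t,hx))&x\in\Om\cup\partial_D\Om,\\1&x\in\partial_N\Om,\\0&x\notin\overline\Om,\end{cases}
\qquad D_h(t,S):=\int_S(1-\rho_h(t))\,d\hn.
\]
Thus $D_h(t,S)$ is the energy still needed to open $S$ completely. The function $\rho_h$ is nondecreasing in $t$, and $\rho_h(t)\ge\varphi(\sqrt h|[w_h(t)]|)$. A change of variables gives
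\begin{equation}\label{Fh}
\Fs_h(t):=h^{1-N}\Es_h(t)=\int_\Om f_h(e(v_h(t)))\,dx+\sqrt hf^\infty(\Ec v_h(t))(\Om)+\int_{\Om\cup\partial_D\Om}\rho_h(t)\,d\hn.
\end{equation}
By (H1), the maps $Df_h$ are uniformly Lipschitz, $f_h\to Q$ and $Df_h\to2\mathbb C$ locally uniformly, and
\begin{equation}\label{fh}
c\,\big(|\zeta|^2\wedge\sqrt h|\zeta|\big)\le f_h(\zeta)\le C|\zeta|^2,\qquad|Df_h|^2\le Cf_h.
\end{equation}

\begin{lemma}\label{basic}
For every $t\in[0,T]$ and $z\in\Zs$ we have
\begin{gather}
\int_\Om f_h(e(v_h(t)))\,dx\le\int_\Om f_h(e(z+g^h(t)))\,dx+D_h(t,J_z)+\eps_h,\label{stab}\\
\Fs_h(t)\le\Fs_h(0)+\int_0^t\!\!\int_\Om Df_h(e(v_h(\tau))):e(\dot g(\tau))\,dx\,d\tau+o(1)\quad\text{as }h\to+\infty.\label{above}
\end{gather}
Moreover $\Fs_h(t)$ and $\|Df_h(e(v_h(t)))\|$ are bounded uniformly in $h$ and $t$.
\end{lemma}

\begin{proof}
Test \eqref{scheme} with the rescaling of $z+g^h(t)$. Its surface density is at most $1$ on $J_z$ and at most $\rho_h(t)$ elsewhere, and \eqref{stab} follows. Taking $z=0$ and using \eqref{fh}, we bound the bulk energy and $\|Df_h(e(v_h(t)))\|$.

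Next test \eqref{scheme} with the rescaling of $v_h(t^h_{i-1})+\delta_i$, where $\delta_i:=g(t_i^h)-g(t^h_{i-1})$. The jumps and the Cantor part are unchanged, so
\[
\Fs_h(t_i^h)\le\Fs_h(t_{i-1}^h)+\int_\Om Df_h(e(v_h(t^h_{i-1}))):e(\delta_i)\,dx+C\|e(\delta_i)\|^2+\eps_i^h.
\]
Since $g$ is absolutely continuous, $\sum_i\|e(\delta_i)\|^2\to0$, and the integral of $\|e(\dot g)\|$ over one time step tends to zero uniformly. Summing over $i$ gives \eqref{above}, uniformly in $t$. Finally $\Fs_h(0)\le C\|e(g(0))\|^2+\hn(\bar\Gamma)+\eps_h$, so $\Fs_h(t)$ is bounded.
\end{proof}

\section{The main results}\label{mainsec}

\begin{theorem}\label{main}
Let $N\ge2$ and $g\in AC([0,T];H^1(\Om;\R^N))$. Assume {\rm(H1)}, {\rm(H2)} and \eqref{init}, and let $(u_h,\psi_h)$ be any discrete in time evolutions as in Section \ref{discr}. There are a subsequence, independent of $t$, and a quasistatic evolution of brittle fractures $(v(t),K(t))$ relative to $\bar\Gamma$ and $g$ such that the following holds for every $t\in[0,T]$.
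\begin{itemize}
\item[(a)] $e(v_h(t))\to e(v(t))$ strongly in $L^1(\Om)$.
\item[(b)] $h^{1-N}\Es_h(t)\to\Es(t)$. More precisely, $h^{1-N}f^\infty(\Ec u_h(t))(\Om_h)\to0$ and
\[
h^{1-N}\int_{\Om_h}f(e(u_h(t)))\,dx\to\int_\Om Q(e(v(t)))\,dx,\qquad
h^{1-N}\int\varphi(\psi_h(t))\,d\hn\to\hn(K(t)).
\]
\item[(c)] The measures $\varphi(\psi_h(t,h\,\cdot))\,\hn$ converge weakly$^*$ to $\hn\res K(t)$.
\item[(d)] Every subsequence has a further subsequence along which $|v_h(t)|\to+\infty$ a.e.\ in a set $A\subseteq\Om$ and $v_h(t)\to v$ a.e.\ in $\Om\setminus A$. Here $A$ has finite perimeter, $\partial^*A\tsub K(t)\cup\partial_N\Om$, and $v\in GSBD^2(\Om)$ satisfies $v=0$ on $A$, $J_v^{g(t)}\tsub K(t)$ and $e(v)=e(v(t))$.
\end{itemize}
\end{theorem}

The set $A$ consists of unstrained pieces that have broken off the body. The energy cannot control their position.

If $f=Q$, $\varphi=\one_{]0,+\infty[}$, $\bar\psi_h=\one_{h\bar\Gamma}$ and $\mathcal Y=GSBD^2$, the rescaled problem depends on $h$ only through the subdivision and the tolerances. It is the incremental problem of \cite{FM} for \eqref{griffith}. So Theorem \ref{main} contains the following extension of \cite{FS}.

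\begin{corollary}\label{exist}
In every dimension $N\ge2$, and for all $\Om$, $\partial_D\Om$, $Q$, $\bar\Gamma$, $g$ as in Section \ref{prel}, there exists a quasistatic evolution of brittle fractures. As the time step vanishes, the incremental solutions of the Francfort--Marigo model converge to such an evolution, up to a subsequence, in the sense of Theorem \ref{main}.
\end{corollary}

\section{Proof of Theorem \ref{main}}\label{proofsec}

We define the limit crack as the largest set along which the body can asymptotically be cut at no cost. This is in the spirit of the $\sigma$-convergence of Giacomini and Ponsiglione \cite{GP}. For a ball $B$ of radius $r$ and a half-space $\Pi$ let
\[
m_h(t,B,\Pi):=\inf\big\{D_h(t,B\cap\partial^*E)+r^{-1}|(E\triangle\Pi)\cap B|:\ E\text{ of finite perimeter in }B\big\}.
\]
This quantity is nonincreasing in $t$, at most $Cr^{N-1}$, and equicontinuous in $\Pi$. By Helly's theorem and a diagonal argument, we fix a subsequence along which it converges for all $t$, all $\Pi$ and all balls with rational center and radius. This is the subsequence of Theorem \ref{main}. Inserting a rational ball between $B(x,r/2)$ and $B(x,r)$ we find
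\begin{equation}\label{supinf}
\limsup_hm_h(t,B(x,r/2),\Pi)\le4\liminf_hm_h(t,B(x,r),\Pi).
\end{equation}

We call a rectifiable set $\Gamma\subseteq\R^N$, with normal $\nu$, {\it $t$-free} if
\begin{equation}\label{free}
\lim_{r\to0}r^{1-N}\limsup_hm_h\big(t,B(x,r),\Pi(x,\nu(x))\big)=0\qquad\text{for $\hn$-a.e. }x\in\Gamma.
\end{equation}
The sign of $\nu$ is irrelevant, since $E$ can be replaced by its complement. By \eqref{supinf}, it is enough to verify \eqref{free} along some further subsequence.

\begin{lemma}\label{crack}
For every $t$ there is a $t$-free set $\hat K(t)$ such that $\Gamma\tsub\hat K(t)$ for every $t$-free $\Gamma$. For $s\le t$ we have $\bar\Gamma\cup\partial_N\Om\tsub\hat K(s)\tsub\hat K(t)\tsub\overline\Om$. Every weak$^*$ limit point $\lambda$ of the measures $\rho_h(t)\hn$ satisfies $\lambda\ge\hn\res\hat K(t)$.
\end{lemma}

\begin{proof}
Let $\beta(\eps)$ be the infimum of $\hn(B_1\cap\partial^*E)$ over the sets with $|(E\triangle\Pi(0,\nu))\cap B_1|\le\eps$. By lower semicontinuity of the perimeter, $\beta(\eps)\to\omega_{N-1}$ as $\eps\to0$. Let $x$ be a point at which the limit in \eqref{free} is zero. For $r$ small and then $h$ large, an almost optimal set $E$ gives
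\[
\int_{B(x,r)}\rho_h(t)\,d\hn\ge\hn(B(x,r)\cap\partial^*E)-D_h(t,B(x,r)\cap\partial^*E)\ge(\beta(\eps)-\eps)r^{N-1}.
\]
By \eqref{dens}, $\lambda\ge\hn\res\Gamma$ for every $t$-free $\Gamma$. So $t$-free sets lie in $\overline\Om$ up to null sets, and have uniformly bounded measure by Lemma \ref{basic}. A countable union of $t$-free sets is $t$-free. We may therefore take for $\hat K(t)$ one of maximal measure. It increases with $t$ because $m_h$ decreases.

Let $\Gamma:=\bar\Gamma\cup\partial_N\Om$. By \eqref{init}, $D_h(0,\Gamma)\to0$. Almost every $x\in\Gamma$ lies on a $C^1$ hypersurface $\Sigma$ with $\hn(B(x,r)\cap\Sigma\setminus\Gamma)=o(r^{N-1})$. Choosing for $E$ one side of $\Sigma$, we see that $\Gamma$ is $0$-free.
\end{proof}

We set $K(t):=\hat K(t)\setminus\partial_N\Om$. Lemma \ref{crack} gives
\begin{equation}\label{lscK}
\hn(K(t))\le\liminf_h\int_{\Om\cup\partial_D\Om}\rho_h(t)\,d\hn.
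\end{equation}
The next lemma uses the reflection argument of \cite{FL}, with the sets provided by \eqref{free} in place of level sets.

\begin{lemma}\label{transfer}
For every $t\in[0,T]$ and $v\in GSBD^2(\Om)$,
\begin{equation}\label{limstab}
\limsup_h\int_\Om f_h(e(v_h(t)))\,dx\le\int_\Om Q(e(v))\,dx+\hn(J_v^{g(t)}\setminus K(t)).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{density} we may assume that $v=g(t)+z$ with $z\in\Zs$. The last term is then $\hn(J_z\setminus\hat K(t))$. Fix $\sigma\in\,]0,1/10[$. Given $x\in J_z\cap\hat K(t)$ with normal $\nu$, we use coordinates $(y',s)$ for the point $x+y'+s\nu$, $y'\perp\nu$. We put
\[
B:=B(x,r),\qquad\Pi:=\Pi(x,\nu),\qquad S:=\{|y'|<(1-6\sigma)r,\ |s|<2\sigma r\}.
\]
For almost every such $x$ and all small $r$, rectifiability gives
\begin{equation}\label{flat}
\hn(J_z\cap B)\ge\tfrac12\omega_{N-1}r^{N-1},\qquad\hn(J_z\cap\overline B\setminus S)\le C\sigma r^{N-1}.
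\end{equation}
Moreover, either $B\subseteq\Om$, or $x$ is a point of differentiability of $\partial\Om$ and we can take for $\nu$ the inner normal. In the second case $B\cap\partial\Om\subseteq\{|s|<\sigma r\}$ and $|(\Om\triangle\Pi)\cap B|=o(r^N)$.

Let $E_h$ be almost optimal for $m_h(t,B,\Pi)$. We modify it twice. First, if $x\in\partial\Om$, we replace $E_h$ by $E_h\cap\Om$. The new boundary is contained in $\partial\Om\cap E_h^{(1)}$, up to a null set. Apply the $BV$ trace inequality on the exterior of $\Om$ to $\chi\one_{E_h}$, where $\chi\in C_c^1(B)$, $0\le\chi\le1$, $\chi=1$ on $S$ and $|\nabla\chi|\le(\sigma r)^{-1}$. Since $\rho_h=0$ outside $\overline\Om$, we get
\[
\hn(S\cap\partial\Om\cap E_h^{(1)})\le C\big(D_h(t,B\cap\partial^*E_h)+(\sigma r)^{-1}|B\cap E_h\setminus\Om|\big).
\]
Second, in both cases, we add $\{s>s_h^+\}$ to the set and remove $\{s<-s_h^-\}$ from it. By Fubini's theorem, $s_h^\pm\in\,]\sigma r,2\sigma r[$ can be chosen so that the new boundary in $B$ has measure at most $C(\sigma r)^{-1}|(E_h\triangle\Pi)\cap B|$.

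By \eqref{free}, for all small $r$ the modified sets satisfy
\begin{equation}\label{cheap}
\limsup_hD_h(t,S\cap\partial^*E_h)\le\sigma r^{N-1},\qquad E_h\cap S\subseteq\Om.
\end{equation}
The Vitali--Besicovitch theorem provides finitely many such balls, with disjoint closures and radii $r_j<\sigma$, which cover $J_z\cap\hat K(t)$ up to $\hn$ measure $\sigma$. By \eqref{flat}, $\sum_jr_j^{N-1}\le C\hn(J_z)$. So their union $V_\sigma$ has volume at most $C\sigma$.

Let $z_h:=z$ outside the cylinders $S$, and in each of them let
\[
z_h(y',s):=\begin{cases}z(y',4\sigma r-s)&\text{in }S\cap E_h,\\z(y',-4\sigma r-s)&\text{in }S\setminus E_h.\end{cases}
\]
Only values of $z$ in $B\setminus S$ are used here. If $x\in\partial\Om$, the second line is zero. Hence $z_h\in\Zs$. There is no jump on the two bases of $S$. In $\overline B$, the jump set of $z_h$ is contained in the union of $S\cap\partial^*E_h$, of the lateral boundary of $S$, and of $J_z\cap\overline B\setminus S$ together with its two reflections. By \eqref{flat} and \eqref{cheap},
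\[
\limsup_hD_h(t,J_{z_h})\le\hn(J_z\setminus\hat K(t))+C\sigma,\qquad\|\nabla z_h-\nabla z\|^2\le C\int_{V_\sigma}|\nabla z|^2\,dx,
\]
with $C$ independent of $\sigma$. Now use $z_h$ in \eqref{stab}. We have $|f_h(\zeta)-f_h(\zeta')|\le C(|\zeta|+|\zeta'|)|\zeta-\zeta'|$, $g^h(t)\to g(t)$ in $H^1$, and $\int f_h(e(v))\to\int Q(e(v))$ by dominated convergence. Letting $h\to+\infty$ and then $\sigma\to0$ we obtain \eqref{limstab}.
\end{proof}

We must still show that limits of the displacements jump only on $\hat K(t)$. This is where Theorem \ref{sep} enters.

\begin{lemma}\label{jumps}
Fix $t$. Every subsequence has a further subsequence for which there are a set $A\subseteq\Om$ of finite perimeter and $w\in GSBD^2(\R^N)$, vanishing on $A$ and outside $\Om$, such that
\[
w_h(t)\to w\ \text{ a.e. outside }A,\qquad|w_h(t)|\to+\infty\ \text{ a.e. in }A,\qquad e(w_h(t))\weak e(w)\ \text{ in }L^1(\Om\setminus A).
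\]
Moreover $J_w\cup\partial^*A\tsub\hat K(t)$.
\end{lemma}

\begin{proof}
We omit $t$ from $v_h$ and $w_h$. Write $e(w_h)=p_h+p_h'$, where $p_h':=e(v_h)\one_{\{|e(v_h)|>\sqrt h\}}$. By Lemma \ref{basic}, \eqref{Fh} and \eqref{fh}, the measures
\[
\lambda_h:=(|p_h|^2+\sqrt h|p_h'|)\,dx+\sqrt h|\Ec w_h|+\big((\sqrt h|[w_h]|)\wedge1\big)\hn\res J_{w_h}
\]
have bounded mass. Proposition \ref{compact} gives everything but the last assertion. We may assume that $\lambda_h$ converges weakly$^*$ to a measure $\lambda$.

Let $\bar w:=w$ outside $A$ and $\bar w:=\infty$ in $A$. At $\hn$-a.e.\ $x\in J_w\cup\partial^*A$, with normal $\nu$ suitably oriented, two things hold. First, $\lambda(\overline B(x,r))\le M_xr^{N-1}$ for some $M_x<+\infty$ and all small $r$. Second, $\bar w$ has an approximate limit $b\in\R^N$ from $\Pi:=\Pi(x,\nu)$, and an approximate limit $b'\in\R^N\cup\{\infty\}$, $b'\ne b$, from the other side. Indeed, $J_w$ does not meet $A^{(1)}$. Where $A$ has density zero we take the two traces of $w$. On $\partial^*A$ we take $b'=\infty$, and $b$ is the trace of $w$ from outside $A$.

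Fix such an $x$ and $\theta>0$. Let $R:=R(N,M_x+1,\theta)$, and choose $\kappa>0$ with $2R\kappa\le|b'-b|$. Put $B:=B(x,r)$ and $U_h(y):=(w_h(x+ry)-b)/\kappa$ for $y\in B_1$. When $\sqrt h\kappa\ge1$,
\[
\mu_{U_h}(B_1)\le r^{1-N}\Big(\lambda_h(B)+\frac1\kappa\int_B|p_h|\,dy\Big).
\]
By H\"older's inequality, the upper limit of the right-hand side is at most $M_x+C\kappa^{-1}(M_xr)^{1/2}$. This is less than $M_x+1$ for small $r$. So Theorem \ref{sep} applies to $U_h$ for large $h$. Scaling back, we obtain sets $E_h\subseteq B$ with
\[
D_h(t,B\cap\partial^*E_h)\le\theta r^{N-1}+\big(1-\varphi(\sqrt h\kappa)\big)\hn(\{|[w_h]|\ge\kappa\}).
\]
The last term tends to zero, because $\hn(\{|[w_h]|\ge\kappa\})\le\lambda_h(\R^N)$. Moreover
\[
\limsup_h|(E_h\triangle\Pi)\cap B|\le\theta r^N+|\{|\bar w-b|\ge\kappa\}\cap B\cap\Pi|+|\{|\bar w-b|\le R\kappa\}\cap B\setminus\Pi|,
\]
and the last two terms are $o(r^N)$. Thus $\limsup_{r\to0}r^{1-N}\limsup_hm_h(t,B,\Pi)\le2\theta$ along the present subsequence. Since $\theta$ is arbitrary, \eqref{supinf} shows that $J_w\cup\partial^*A$ is $t$-free.
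\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1: minimality and convergence of the strains.}
Fix $t$. Take a subsequence, $A$ and $w$ as in Lemma \ref{jumps}, and let $v:=(w+g(t))\one_{\Om\setminus A}$. Then $v\in GSBD^2(\Om)$ and $(v-g(t))\one_\Om=w-g(t)\one_A$. Hence $J_v^{g(t)}\tsub K(t)$.

Let $e_h:=e(v_h(t))$ and $e_h':=e_h\one_{\{|e_h|\le h^{1/4}\}}$. By \eqref{fh}, $\|e_h-e_h'\|_{L^1}\le Ch^{-1/4}$. By (H1), $f_h(e_h)\ge(1-o(1))Q(e_h')$ uniformly in $\Om$. So $e'_h$ is bounded in $L^2(\Om)$ and converges weakly to $e(v)$ in $L^2(\Om\setminus A)$. Since $e(v)=0$ in $A$, Lemma \ref{transfer} gives
\begin{align*}
\int_\Om Q(e(v))\,dx&\le\liminf_h\int_{\Om\setminus A}Q(e_h')\,dx\le\limsup_h\int_\Om Q(e_h')\,dx\\
&\le\limsup_h\int_\Om f_h(e_h)\,dx\le\int_\Om Q(e(v))\,dx.
\end{align*}
Therefore $e_h'\to e(v)$ in $L^2(\Om)$, and
\begin{equation}\label{bulk}
e_h\to e(v)\quad\text{in }L^1(\Om),\qquad\int_\Om f_h(e_h)\,dx\to\int_\Om Q(e(v))\,dx.
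\end{equation}
By Lemma \ref{transfer} again, $v$ has the minimality property (c) of Definition \ref{qse}.

Give $L^2$ the scalar product induced by $\mathbb C$. Let $P_t$ be the orthogonal projection onto the closure of the linear space $\{e(y):y\in GSBD^2(\Om),\ J_y^0\tsub K(t)\}$, where $J^0_y$ refers to the boundary datum zero. Minimality implies
\begin{equation}\label{proj}
e(v)=(I-P_t)\,e(g(t)).
\end{equation}
So $e(v)$ does not depend on the further subsequence, and \eqref{bulk} holds without extracting it. We define $v(t)$ to be any one of these functions $v$. This proves (a) and (d) of the theorem. Irreversibility is contained in Lemma \ref{crack}. By \eqref{Fh}, \eqref{lscK} and \eqref{bulk},
\begin{equation}\label{liminfE}
\Es(t)\le\liminf_h\Fs_h(t).
\end{equation}

{\it Step 2: the initial time.}
Test \eqref{scheme} for $i=0$ with the rescaling of $g(0)+z$, $z\in\Zs$, and then use Proposition \ref{density}. For every $y\in GSBD^2(\Om)$ we get
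\[
\Es(0)\le\limsup_h\Fs_h(0)\le\int_\Om Q(e(y))\,dx+\hn(J_y^{g(0)}\cup\bar\Gamma).
\]
For $y=v(0)$ the right-hand side is at most $\Es(0)$, because $J^{g(0)}_{v(0)}\cup\bar\Gamma\tsub K(0)$. Hence Definition \ref{qse}(b) holds, and $\Fs_h(0)\to\Es(0)$.

{\it Step 3: the energy balance.}
For each $\tau$, the stresses $Df_h(e(v_h(\tau)))$ converge in measure to $2\mathbb Ce(v(\tau))$. They are uniformly bounded in $L^2$, so they also converge weakly in $L^2$. By \eqref{above} and dominated convergence,
\begin{equation}\label{limsupE}
\limsup_h\Fs_h(t)\le\Es(0)+2\int_0^t\!\!\int_\Om\mathbb Ce(v(\tau)):e(\dot g(\tau))\,dx\,d\tau.
\end{equation}
Conversely, let $s<s'$ and test the minimality of $v(s)$ with $v(s')-g(s')+g(s)$. This gives
\[
\Es(s')-\Es(s)\ge2\int_s^{s'}\!\!\int_\Om\mathbb Ce(v(s')):e(\dot g(\tau))\,dx\,d\tau-\int_\Om Q\big(e(g(s')-g(s))\big)\,dx.
\]
The projections $P_\tau$ increase with $\tau$, so they have strong one-sided limits everywhere. By \eqref{proj}, the bounded map $\tau\mapsto e(v(\tau))\in L^2$ has one-sided limits too. It is thus continuous outside a countable set. Sum the last inequality over subdivisions of $[0,t]$ with vanishing mesh. In the limit, $\Es(t)$ is at least the right-hand side of \eqref{limsupE}. Together with \eqref{liminfE} and \eqref{limsupE}, this proves the energy balance and $\Fs_h(t)\to\Es(t)$.

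In view of \eqref{lscK} and \eqref{bulk}, the three terms in \eqref{Fh} then converge separately, which is (b). Finally, every weak$^*$ limit point of $\rho_h(t)\hn$ dominates $\hn\res\hat K(t)$ and has the same mass. This gives (c).
\end{proof}

\section{A separation result}\label{sepsec}

We now prove Theorem \ref{sep}. In this section $C$ denotes constants depending only on $N$.

For a Borel map $u:\R^N\to\R^N$ put
\[
\delta_u(x,y):=\Big|(u(y)-u(x))\cdot\frac{y-x}{|y-x|}\Big|\wedge1.
\]
We say that a finite measure $\mu$ {\it controls} $u$ if, for every $\xi\in\Sp$, there is a measurable family of measures $\mu^\ell$ on the lines $\ell$ parallel to $\xi$ such that
\begin{equation}\label{control}
\int\mu^\ell\,d\ell\le\mu,\qquad\delta_u(x,y)\le\mu^\ell([x,y])\quad\text{for a.e. $\ell$ and a.e. }x,y\in\ell.
\end{equation}
Here $d\ell$ is the Lebesgue measure on $\xi^\perp$. If $u\in X(U)$, the slicing properties in Section \ref{prel} give \eqref{control} with $\mu=\mu_u$ for the segments contained in $U$. One takes for $\mu^\ell$ the variation of $u\cdot\xi$ on $\ell$, with its atoms truncated at $1$.

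We begin with two lemmas on rigid motions. Set $G_a:=|\nabla a|/(1+|a|)$.

\begin{lemma}\label{rigid}
Let $B$ be a ball of radius $r$, and let $a,b$ be rigid motions.
\begin{itemize}
\item[(a)] For every $\beta>0$ there is $c=c(N,\beta)>0$ such that $\{(x,\xi)\in B\times\Sp:|a(x)\cdot\xi|<c\|a\|_B\}$ has measure at most $\beta|B|$.
\item[(b)] $\int_BG_a\,dx\le Cr^{N-1}$ and $\int_B|G_a-G_b|\,dx\le Cr^{N-1}(\|a-b\|_B\wedge1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $B=B_1$ and $\|a\|_B=1$. These maps form a compact set, and each of them satisfies $a(x)\cdot\xi\neq0$ almost everywhere. The claim follows by contradiction.

(b) Suppose $\nabla a\ne0$. Being skew-symmetric, $\nabla a$ has an invariant plane on which it acts as a rotation multiplied by its operator norm. It commutes with the orthogonal projection $\pi$ onto that plane. Hence $|a(x)|\ge|\pi a(x)|\ge C^{-1}|\nabla a|\,|\pi x-z|$ for some point $z$ of the plane. So $G_a\le C/|\pi x-z|$, which gives the first bound. The second follows from the first and from
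\[
|G_a-G_b|\le|\nabla(a-b)|+G_b|a-b|,\qquad r|\nabla(a-b)|\le C\|a-b\|_B.\qedhere
\]
\end{proof}

The next lemma is a variant of the Korn--Poincar\'e inequalities of \cite{CCF,CC3}, and we use their simplex argument.

\begin{lemma}\label{KP}
Let $\mu$ control $u$, and let $B$ be a ball of radius $r$. There is a rigid motion $a$ such that $\int_B|u-a|\wedge1\,dx\le Cr\mu(B)$.
\end{lemma}

\begin{proof}
By scaling let $r=1$. Polar coordinates and \eqref{control} give $\int_B\int_B\delta_u\,dx\,dy\le C\mu(B)$. By averaging we find points $z_0,\dots,z_N\in B$, close to the vertices of a fixed nondegenerate simplex, such that
\[
\sum_{i<j}\delta_u(z_i,z_j)+\sum_i\int_B\delta_u(x,z_i)\,dx\le C\mu(B).
\]
Write the affine map which agrees with $u$ at these points as $a(x)+\zeta(x-z_0)$, with $a$ rigid and $\zeta$ symmetric. We have $\zeta(z_i-z_j)\cdot(z_i-z_j)=(u(z_i)-u(z_j))\cdot(z_i-z_j)$. By polarization, $|\zeta|\wedge1\le C\mu(B)$. For $x\in B$,
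\[
(u(x)-a(x))\cdot(x-z_i)=(u(x)-u(z_i))\cdot(x-z_i)+\zeta(z_i-z_0)\cdot(x-z_i).
\]
Every vector $p$ satisfies $|p|\le C\max_i|p\cdot(x-z_i)|$, as one sees by taking differences. Hence $|u(x)-a(x)|\wedge1\le C\sum_i\delta_u(x,z_i)+C(|\zeta|\wedge1)$, and we integrate over $B$.
\end{proof}

For a cube $q$ with center $x_q$ and diameter $r_q$, let $B_q:=B(x_q,3r_q)$. Let $a_q$ be the rigid motion given by Lemma \ref{KP} in $B_q$. Suppose that $q$ and $q'$ touch and that $r_q/2\le r_{q'}\le2r_q$. Then $q'\subseteq B_q\cap B_{q'}$. Integrating $|a_q-a_{q'}|\wedge1$ over $q'$ and using Lemma \ref{rigid}(a), we get
\begin{equation}\label{neigh}
r_q^{N-1}\big(\|a_q-a_{q'}\|_{B_q}\wedge1\big)\le C\big(\mu(B_q)+\mu(B_{q'})\big).
\end{equation}

We next choose a local scale $d(x)$ for a measure. The measure has density bounded below above that scale, and mostly small density at that scale. The proof uses the familiar device of doubling balls with thin boundary layers.

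\begin{lemma}\label{scale}
For every $\eps\in\,]0,1[$ there is $\eta=\eta(N,\eps)>0$ with the following property. For every finite measure $\mu_1$ on $\R^N$ there are a $1$-Lipschitz function $d:\R^N\to[0,3\eps]$ and a Borel set $Y$, with $\mu_1(Y)\le\eps\mu_1(\R^N)$, such that:
\begin{itemize}
\item[(a)] $\mu_1(B(x,50s))\ge\eta s^{N-1}$ whenever $0<s<\eps$ and $d(x)\le s$;
\item[(b)] if $d(x)>0$, then $\mu_1(B(x,d(x)))\le\eps\,d(x)^{N-1}$ or $B(x,d(x))\subseteq Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s_k:=10^{-k}\eps$ and $\Theta_k(x):=s_k^{1-N}\mu_1(B(x,5s_k))$ for $k\ge0$. With $\eta$ to be fixed below, call $(x,k)$ {\it light} if $\Theta_k(x)\le\eta$. Call it {\it doubling} if $\Theta_k(x)\le10^{N-1}\eta$ and $\Theta_{k+1}(x)>\eta$.

For $k=0,1,\dots$ in turn, consider the points $x$ outside the balls already selected for which $(x,k)$ is light or doubling. Take a maximal subset with mutual distances at least $s_k$, and select the balls of radius $s_k$ centered at its points. Denote all the selected balls by $B^i=B(x_i,r_i)$. The balls $\frac12B^i$ are disjoint, and
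\begin{equation}\label{cover}
\text{if $(x,k)$ is light or doubling, then $x\in B^i$ for some $i$ with $r_i\ge s_k$.}
\end{equation}
We claim that
\begin{equation}\label{pack}
\sum_i\mu_1(3B^i)\le C\mu_1(\R^N).
\end{equation}
A doubling ball satisfies $\mu_1(5B^i)\le100^{N-1}\mu_1(\frac12B^i)$, so we need only consider the light balls. Let $(x,k)$ be light and $|y-x|<4s_k$. Then $\Theta_{k+1}(y)\le10^{N-1}\eta$, so either $(y,k+1)$ is doubling or $(y,k+2)$ is light. By \eqref{cover}, $y$ is not the center of a selected ball of radius less than $s_{k+2}$. Consequently, if the triples of two selected light balls meet, their radii differ by a factor at most $100$. Since the half balls are disjoint, these triples have bounded overlap. This proves \eqref{pack}.

Let $n$ be a positive integer. For each $i$ choose $t_i\in[2r_i,3r_i]$ such that the shell $Y_i:=\{t_i-r_i/n\le|x-x_i|<t_i\}$ satisfies $\mu_1(Y_i)\le\mu_1(3B^i)/n$. By \eqref{pack} we can fix $n=n(N,\eps)$ so that $Y:=\bigcup_iY_i$ satisfies $\mu_1(Y)\le\eps\mu_1(\R^N)$. We take $\eta:=\eps(20n)^{1-N}$ and
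\[
d(x):=\sup_i\,(t_i-|x-x_i|)^+.
\]

To prove (a), choose $k$ with $s<s_k\le10s$. We have $d\ge r_i$ on $B^i$, and $d(x)<s_k$. By \eqref{cover}, $(x,k)$ is not light, and (a) follows.

To prove (b), note that the selected balls with radius above a given positive number form a locally finite family. So if $d(x)>0$ the supremum is attained at some $i$, and $B(x,d(x))\subseteq B(x_i,t_i)$. If $d(x)\le r_i/(2n)$, then $B(x,d(x))\subseteq Y_i$. Otherwise $\mu_1(B(x,d(x)))\le10^{N-1}\eta r_i^{N-1}\le\eps\,d(x)^{N-1}$.
\end{proof}

From now on $u$ and $M$ are as in Theorem \ref{sep}, and $\eps\in\,]0,1[$ is a parameter. We denote by $C_*$ and $c_*$ positive constants depending only on $N$, $M$ and $\eps$.

We first discard the regions of high density. Consider all the balls $B(x,s)$ such that $\mu_u(B(x,s)\cap B_1)>(M/\eps)s^{N-1}$. Their radii are less than $1$. By Vitali's covering lemma they are covered by a set $\omega=\bigcup_jB(y_j,5s_j)$ with $\sum_js_j^{N-1}\le\eps$. Let $\tilde u:=u$ in $B_1\setminus\omega$ and $\tilde u:=0$ in the rest of $\R^N$. Put
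\[
\mu_1:=\mu_u\res(B_1\setminus\omega)+\hn\res\partial B_1,\qquad\mu_2:=\sum_j\hn\res\partial B(y_j,5s_j),\qquad\mu:=\mu_1+\mu_2.
\]
A segment which meets none of these spheres lies in $B_1\setminus\omega$ or in its complement. Hence $\mu$ controls $\tilde u$: we restrict the measures $\mu_u^\ell$ to $B_1\setminus\omega$ and add a unit mass at each intersection of $\ell$ with a sphere. Moreover
\begin{equation}\label{upper}
\mu_1(B(x,s))\le C_*s^{N-1}\ \text{ for all }x,s,\qquad\mu(\R^N)\le CM,\qquad\mu_2(\R^N)+|\omega|\le C\eps.
\end{equation}

Let $\eta$, $d$ and $Y$ be given by Lemma \ref{scale} for $\mu_1$. Let $\Ws$ be the family of the maximal dyadic cubes $q$ with $10r_q\le\inf_qd$. It is a locally finite partition of the open set $\{d>0\}$, and
\begin{equation}\label{whit}
10r_q\le d\le22r_q\ \text{ on }q,\qquad7r_q\le d\le25r_q\ \text{ on }B_q.
\end{equation}
So the diameters of touching cubes differ by a factor at most $2$, and the overlap of the balls $B_q$ is at most $C$. The rigid motions $a_q$ now refer to $\tilde u$ and $\mu$. We call $q\in\Ws$ {\it small} if $220r_q<\eps$.

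\begin{lemma}\label{link}
To every small cube $q$ one can associate $q^+\in\Ws$ so that $4r_q\le r_{q^+}\le22r_q$, $|x_q-x_{q^+}|\le C_*r_q$, and
\[
\sum_{q\text{ small}}r_q^{N-1}\big(\|a_q-a_{q^+}\|_{B_q}\wedge1\big)\le C_*.
\]
\end{lemma}

\begin{proof}
For $x$ in a small cube and $\xi\in\Sp$, let $\tau(x,\xi)\in\,]0,+\infty]$ be the first $\tau>0$ such that $d(x+\tau\xi)=10d(x)$. When it is finite, put
\[
I(x,\xi):=[x,x+\tau(x,\xi)\xi],\qquad m(x,\xi):=\min_{I(x,\xi)}d.
\]
Note that $\tau(x,\xi)\ge9d(x)$, and that $d\le10d(x)$ on $I(x,\xi)$.

{\it Step 1: choice of the segments.}
Let $q$ be small, $r:=r_q$, $x\in q$ and $L\ge1$. Consider $V:=B(x,Lr)\cap\{d\le220r\}$. By Lemma \ref{scale}(a) and \eqref{upper}, a disjoint family of balls of radius $50\cdot220r$ centered in $V$ has at most $C_*L^{N-1}$ members. Hence $|V|\le C_*L^{N-1}r^N$. If $\tau(x,\xi)>Lr$, the whole radius of $B(x,Lr)$ in direction $\xi$ lies in $V$. So these directions have measure at most $C_*/L$. We fix $L=L(N,M,\eps)$ such that this is at most $1/8$.

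Let $B_q':=B(x_q,(L+1101)r)$. Call a line $\ell$ {\it thin for $q$} if
\begin{equation}\label{thin}
\mu_1\big(\{y\in B'_q:\operatorname{dist}(y,\ell)<s\}\big)\le Ws^{N-1}\qquad\text{for all }s>0.
\end{equation}
For a fixed $\xi$, apply the weak type inequality for the maximal function to the projection of $\mu_1\res B_q'$ onto $\xi^\perp$. By \eqref{upper}, the lines parallel to $\xi$ which are not thin have measure at most $C_*r^{N-1}/W$. We fix $W=W(N,M,\eps)$ so that they cover at most a quarter of $q$.

We call $(x,\xi)\in q\times\Sp$ {\it admissible} if
\[
\tau(x,\pm\xi)\le Lr,\qquad x+\R\xi\text{ is thin for }q,\qquad m(x,\xi)\ge m(x,-\xi).
\]
The first two conditions are even in $\xi$, and hold together on at least half of $q\times\Sp$. So the admissible pairs fill at least a quarter of $q\times\Sp$.

{\it Step 2: the segments have bounded overlap.}
Fix $\xi$, a line $\ell$ parallel to $\xi$, and $p\in\ell$. Let $X_p$ be the set of the points $x\in\ell$, in small cubes, such that $(x,\xi)$ is admissible and $p\in I(x,\xi)$. We claim that
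\begin{equation}\label{overlap}
\int_{X_p}\frac{d\mathcal H^1(x)}{d(x)}\le C_*.
\end{equation}
On $X_p$ we have $|x-p|\le Ld(x)$. So each set $X_p\cap\{2^j\le d<2^{j+1}\}$ contributes at most $2L$, and we have to bound the number of nonempty ones. It suffices to show that $k\le C_*$ whenever $x_1,\dots,x_k\in X_p$ satisfy $d(x_{i+1})>10d(x_i)$.

Order $\ell$ in the direction $\xi$, so that $x_i\le p$. Write $I(x_i,-\xi)=[b_i,x_i]$, and let $s:=d(x_1)$. Since $d\le10d(x_i)$ on $[b_i,p]$, we have $x_{i+1}<b_i$. In particular $x_1\in[x_i,p]\subseteq I(x_i,\xi)$ for all $i$. The last condition of admissibility now gives
\[
m(x_i,-\xi)\le m(x_i,\xi)\le s.
\]
Choose $p_i\in[b_i,x_i]$ with $d(p_i)\le s$. As $d(b_i)\ge10s$, we have $p_{i+1}<b_i\le p_i-9s$. So the balls $B(p_i,50s)$ have overlap at most $12$. Each has $\mu_1$ measure at least $\eta s^{N-1}$, by Lemma \ref{scale}(a).

Let $q$ be the cube containing $x_k$. All the $p_i$ lie in $[b_k,p]$, hence within distance $Lr_q$ of $x_k$. Also $50s\le1100r_q$. So all the balls lie in $B_q'$. Since $\ell$ is thin for $q$, \eqref{thin} gives $k\eta s^{N-1}\le12W(50s)^{N-1}$. This proves \eqref{overlap}.

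{\it Step 3: choice of $q^+$.}
Let $T_q$ be the set of the triples $(x,\xi,\sigma)$ with $x\in q$, $(x,\xi)$ admissible and $0<\sigma<r_q$. For such a triple put $y:=x+(\tau(x,\xi)-\sigma)\xi\in I(x,\xi)$, and define
\[
\alpha_q:=r_q^{-2}\int_{T_q}\delta_{\tilde u}(x,y)\,dx\,d\xi\,d\sigma.
\]
For a fixed $\xi$, we have $\delta_{\tilde u}(x,y)\le\mu^\ell(I(x,\xi))$ for almost every $(x,\sigma)$, where $\ell=x+\R\xi$. By \eqref{whit}, Fubini's theorem and \eqref{overlap}, the contribution of this $\xi$ to $\sum_q\alpha_q$ is at most
\[
22\int\!\!\int_\ell\Big(\int_{X_p}\frac{d\mathcal H^1(x)}{d(x)}\Big)\,d\mu^\ell(p)\,d\ell\le C_*\mu(\R^N).
\]
Integrating in $\xi$ we obtain $\sum_q\alpha_q\le C_*$.

Fix $q$ and let $r:=r_q$. On $T_q$ we have $99r\le d(y)\le220r$ and $r\le|y-x|\le Lr$. By \eqref{whit}, $y$ lies in one of at most $C_*$ cubes of $\Ws$, all with diameter in $[4r,22r]$ and within distance $C_*r$ of $q$. By Step 1, we can choose among them a cube $q^+$ for which $T_q':=T_q\cap\{y\in q^+\}$ has measure at least $c_*r^{N+1}$.

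Since $a_{q^+}$ is rigid, $a_{q^+}(x)\cdot\xi=a_{q^+}(y)\cdot\xi$. Therefore
\[
|(a_q-a_{q^+})(x)\cdot\xi|\wedge1\le\big(|\tilde u-a_q|(x)\wedge1\big)+\delta_{\tilde u}(x,y)+\big(|\tilde u-a_{q^+}|(y)\wedge1\big).
\]
We integrate over $T_q'$. By Lemma \ref{rigid}(a), the left-hand side gives at least $c_*r^{N+1}(\|a_q-a_{q^+}\|_{B_q}\wedge1)$. By Lemma \ref{KP}, the first term on the right gives at most $Cr^2\mu(B_q)$. The second gives at most $r^2\alpha_q$. For the third we fix $x$ and use polar coordinates about $x$. As $|y-x|\ge r$, it gives at most
\[
C|q|\,r^{1-N}\int_{q^+}|\tilde u-a_{q^+}|\wedge1\,dy\le Cr^2\mu(B_{q^+}).
\]
Thus
\[
r_q^{N-1}\big(\|a_q-a_{q^+}\|_{B_q}\wedge1\big)\le C_*\big(\mu(B_q)+\alpha_q+\mu(B_{q^+})\big).
\]
A given cube is equal to $q^+$ for at most $C_*$ cubes $q$. Summing over $q$ completes the proof.
\end{proof}

We now sum along chains of cubes, as in the usual proofs of Poincar\'e and Korn inequalities on John domains.

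\begin{lemma}\label{loggrad}
Let $\Ws_1$ be the family of the cubes of $\Ws$ which meet $B_1$. Then $\sum_{q\in\Ws_1}\int_qG_{a_q}\,dx\le C_*$.
\end{lemma}

\begin{proof}
Given $q\in\Ws_1$, let $q_0:=q$ and $q_{j+1}:=q_j^+$, and stop at the first cube $q_n$ which is not small. The diameters grow geometrically. So $n$ is finite, and there is $\Lambda=\Lambda(N,M,\eps)\ge3$ such that $q\subseteq\hat B_{q_j}$ for all $j$, where $\hat B_p:=B(x_p,\Lambda r_p)$. On $q$ we have
\[
G_{a_q}\le G_{a_{q_n}}+\sum_{j<n}|G_{a_{q_j}}-G_{a_{q_{j+1}}}|.
\]
The cubes $q$ whose chain contains a given cube $p$ are disjoint subsets of $\hat B_p$. Hence
\[
\sum_{q\in\Ws_1}\int_qG_{a_q}\,dx\le\sum_{\substack{p\text{ not small}\\\hat B_p\cap B_1\ne\emptyset}}\int_{\hat B_p}G_{a_p}\,dx+\sum_{p\text{ small}}\int_{\hat B_p}|G_{a_p}-G_{a_{p^+}}|\,dx.
\]
In the first sum $\eps/220\le r_p\le\eps$. It has at most $C_*$ terms, each at most $C_*$ by Lemma \ref{rigid}(b). The second sum is at most $C_*$ by Lemmas \ref{rigid}(b) and \ref{link}, because $\|a\|_{\hat B_p}\le C_*\|a\|_{B_p}$ for every affine map $a$.
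\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
Consider the closed set $Z:=\{d=0\}$. By Lemma \ref{scale}(a) and \eqref{dens}, $\mu_1\ge\kappa\hn\res Z$ for some $\kappa=\kappa(N,\eps)\in\,]0,1]$. So $\hn(Z)<+\infty$, and only the jump part of $\mu_u$ charges $Z$. It follows that
\begin{equation}\label{Zjump}
Z\cap B_1\tsub\{|[u]|\ge\kappa\}.
\end{equation}

Call $q\in\Ws$ {\it good} if $\mu(B_q)\le\eta_0r_q^{N-1}$, and {\it bad} otherwise. By \eqref{neigh} we can fix $\eta_0=\eta_0(N)$ so that $\|a_q-a_{q'}\|_{B_q}<1$ for touching good cubes. For such cubes \eqref{neigh} holds without the truncation at $1$.

Assume that $22^{N-1}\eps\le\eta_0/2$. Since $B_q\subseteq B(x_q,d(x_q))$, Lemma \ref{scale}(b) shows that every bad cube satisfies $(\mu_1\res Y+\mu_2)(B_q)\ge\eta_0r_q^{N-1}/2$. By \eqref{upper},
\begin{equation}\label{bad}
\sum_{q\text{ bad}}r_q^{N-1}\le CM\eps.
\end{equation}

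For $R\ge9$ define $\phi:B_1\setminus Z\to[0,1]$ by
\[
\phi:=\frac{\log(1+|a_q|)}{\log R}\wedge1\qquad\text{on }q\cap B_1,\quad q\in\Ws_1.
\]
This function is locally $BV$ in the open set $B_1\setminus Z$. Inside $q$ we have $|\nabla\phi|\le G_{a_q}/\log R$. Across a face between good cubes its jump is at most $\|a_q-a_{q'}\|_{B_q}/\log R$. Across any other face it is at most $1$. Lemma \ref{loggrad}, \eqref{neigh} and \eqref{bad} give
\[
|D\phi|(B_1\setminus Z)\le\frac{C_*}{\log R}+CM\eps.
\]
By the coarea formula there is $t\in\,]1/2,1[$ such that the perimeter of $E:=\{\phi<t\}$ in $B_1\setminus Z$ is at most twice this quantity. The rest of the essential boundary of $E$ lies in $Z\cup\partial B_1$. So $E$ has finite perimeter by Federer's criterion \cite[4.5.11]{Fe}, which says that a set whose essential boundary has finite $\hn$ measure has finite perimeter. By \eqref{Zjump},
\begin{equation}\label{fin1}
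\hn\big(B_1\cap\partial^*E\setminus\{|[u]|\ge\kappa\}\big)\le\frac{C_*}{\log R}+CM\eps.
\end{equation}

Let $x\in q\cap B_1\setminus\omega$ be such that $|u(x)-a_q(x)|<1$. If $|u(x)|\le1$, then $\phi(x)\le\log3/\log R\le1/2$, so $x\in E$. If $|u(x)|\ge R$, then $\phi(x)=1$, so $x\notin E$. Since $|Z|=0$ and $r_q\le\eps$, Lemma \ref{KP} and \eqref{upper} give
\begin{equation}\label{fin2}
\big|\{|u|\le1\}\setminus E\big|+\big|\{|u|\ge R\}\cap E\big|\le|\omega|+C\sum_qr_q\mu(B_q)\le CM\eps.
\end{equation}

Choose first $\eps$ and then $R$, depending only on $N$, $M$ and $\theta$, so that the right-hand sides of \eqref{fin1} and \eqref{fin2} are at most $\theta$. This is the theorem with the jump threshold $\kappa$ in place of $1$. Finally apply this result to $\kappa u$, which satisfies $\mu_{\kappa u}\le\mu_u$. We obtain the theorem as stated, with the constant $R/\kappa$.
\end{proof}

\section{Two auxiliary propositions}\label{auxsec}

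The first proposition gives compactness under a bound on the cohesive energy. We reduce it to Theorem \ref{quoted}(a) by a regularization at the scale $1/h$, with good and bad cubes as in \cite{CC1}. In this section $B$ is a fixed open ball containing $\overline\Om$.

\begin{proposition}\label{compact}
Let $w_h\in X(\R^N)$ vanish outside $\Om$, and let $e(w_h)=p_h+p_h'$, with both terms vanishing outside $\Om$. Assume that the measures
\[
\lambda_h:=(|p_h|^2+\sqrt h|p_h'|)\,dx+\sqrt h|\Ec w_h|+\big((\sqrt h|[w_h]|)\wedge1\big)\hn\res J_{w_h}
\]
have bounded mass. Then there are a subsequence, a set $A\subseteq\Om$ of finite perimeter and $w\in GSBD^2(\R^N)$, vanishing on $A$ and outside $\Om$, such that $w_h\to w$ a.e.\ outside $A$, $|w_h|\to+\infty$ a.e.\ in $A$, and $e(w_h)\weak e(w)$ weakly in $L^1(\Om\setminus A)$.
\end{proposition}

\begin{proof}
Take a grid of cubes $q$ of diameter $r:=1/h$. Let $a_q$ be the rigid motions given by Lemma \ref{KP} in $B_q$ for the function $\sqrt hw_h$, and let $\theta_q:=r^{1-N}\lambda_h(B_q)$. By H\"older's inequality,
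\[
\mu_{\sqrt hw_h}(B_q)\le\lambda_h(B_q)+\sqrt h\int_{B_q}|p_h|\,dx\le Cr^{N-1}(\theta_q+\theta_q^{1/2}),\qquad\mu_{\sqrt hw_h}(\R^N)\le C\sqrt h.
\]
Write $q'\sim q$ if $q'$ touches or equals $q$. Call $q$ good if $\theta_{q'}\le\theta_0$ for all $q'\sim q$, and bad otherwise. If $\theta_0=\theta_0(N)$ is small, \eqref{neigh} gives $\|a_q-a_{q'}\|^2_{B_q}\le C(\theta_q+\theta_{q'})$ for $q$ good and $q'\sim q$. There are at most $Cr^{1-N}$ bad cubes.

Let $(\chi_q)$ be a smooth partition of unity with $|\nabla\chi_q|\le C/r$, such that $\chi_{q'}$ vanishes on $q$ unless $q'\sim q$. Put $\tilde w_h:=h^{-1/2}\sum_q\chi_qa_q$ on the good cubes and $\tilde w_h:=0$ on the bad ones. Then $\hn(J_{\tilde w_h})\le C$. On a good cube $q$, $e(\tilde w_h)$ is the symmetric part of $h^{-1/2}\sum_{q'\sim q}(a_{q'}-a_q)\otimes\nabla\chi_{q'}$. Hence
\[
\int_q|e(\tilde w_h)|^2\,dx\le Ch^{-1}r^{N-2}\sum_{q'\sim q}\theta_{q'}=C\sum_{q'\sim q}\lambda_h(B_{q'}),
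\]
so $e(\tilde w_h)$ is bounded in $L^2$. By Lemma \ref{KP} and the bound on the number of bad cubes,
\[
|\{|\tilde w_h-w_h|>h^{-1/2}\}|\le Cr+Cr\mu_{\sqrt hw_h}(\R^N)\le Ch^{-1/2}.
\]
Apply Theorem \ref{quoted}(a) to $\tilde w_h$ in $B$. After a further extraction we obtain $A$, $w$ and the pointwise convergences.

We may assume that $p_h\weak p$ in $L^2$. Since $p_h'\to0$ in $L^1$, it remains to show that $p=e(w)$ in $\Om\setminus A$. Fix $\xi\in\Sp$ and $s\in\,]0,1[$, and set
\[
\Delta_h(x):=\frac{(w_h(x+s\xi)-w_h(x))\cdot\xi}{s},\qquad\bar p_h(x):=\frac1s\int_0^sp_h(x+\tau\xi)\xi\cdot\xi\,d\tau.
\]
Define $\Delta$ and $\bar p$ in the same way from $w$ and $p$. Let $O_h$ be the set of the $x$ such that $[x,x+s\xi]$ meets $\{|[w_h]|\ge h^{-1/2}\}$. Then $|O_h|\le Cs$, and slicing gives $\int_{\R^N\setminus O_h}|\Delta_h-\bar p_h|\,dx\le Ch^{-1/2}$.

On $F_s:=\{x\in\Om\setminus A:x+s\xi\notin A,\ |\Delta(x)|\le s^{-1/2}\}$ we have $\Delta_h\to\Delta$ almost everywhere. So $(\bar p_h-\Delta)\one_{F_s\setminus O_h}$ tends to zero in measure. Being bounded in $L^2$, it tends to zero in $L^1$. On the other hand $\int_{F_s\cap O_h}|\bar p_h-\Delta|\,dx\le C\sqrt s$, by H\"older's inequality and the bound on $\Delta$. Since $\bar p_h\weak\bar p$, we conclude that
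\[
\int_{F_s}|\bar p-\Delta|\,dx\le C\sqrt s.
\]
As $s\to0$, we have $\bar p\to p\,\xi\cdot\xi$ in $L^2$, $\Delta\to e(w)\xi\cdot\xi$ in measure, and $|(\Om\setminus A)\setminus F_s|\to0$. Hence $p\,\xi\cdot\xi=e(w)\xi\cdot\xi$ a.e.\ in $\Om\setminus A$. Both matrices are symmetric and $\xi$ is arbitrary, so they coincide there.
\end{proof}

The second proposition adds the boundary condition to Theorem \ref{quoted}(b), with no geometric assumption on $\partial_D\Om$.

\begin{proposition}\label{density}
Let $w\in GSBD^2(\R^N)$ vanish outside $\Om$. There are $z_k\in\Zs$ such that $e(z_k)\to e(w)$ in $L^2$ and $\hn(J_{z_k}\setminus J_w)\to0$.
\end{proposition}

\begin{proof}
Let $w_k$ approximate $w$ in $B$ as in Theorem \ref{quoted}(b). The set $U:=B\setminus\overline\Om$ is Lipschitz and has finitely many components. In $U$ we have $w_k\to0$ in measure, $e(w_k)\to0$ in $L^2$ and $\hn(J_{w_k}\cap U)\to0$.

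Apply Theorem \ref{quoted}(c) in each component. We obtain $\omega_k\subseteq U$ and $y_k\in H^1(U;\R^N)$ with $y_k=w_k$ in $U\setminus\omega_k$, $e(y_k)\to0$ in $L^2(U)$ and $|\omega_k|+\hn(\partial^*\omega_k)\to0$. In particular $y_k\to0$ in measure. By Korn's inequality, $y_k\to0$ in $H^1(U;\R^N)$. Extend $y_k$ so that $y_k\to0$ in $H^1(B;\R^N)$, and put $z_k:=(w_k-y_k)\one_\Om\in\Zs$. Then $e(z_k)\to e(w)$ in $L^2$. In $B$ we also have $z_k=(w_k-y_k)\one_{B\setminus\omega_k}$. Hence $J_{z_k}\tsub J_{w_k}\cup\partial^*\omega_k$, and $\hn(J_{z_k}\setminus J_w)\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACD} L. Ambrosio, A. Coscia, G. Dal Maso, Fine properties of functions with bounded deformation, {\it Arch. Rational Mech. Anal.} 139 (1997), 201--238.

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, {\it Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

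\bibitem{Ba} G.I. Barenblatt, The mathematical theory of equilibrium cracks in brittle fracture, {\it Adv. Appl. Mech.} 7 (1962), 55--129.

\bibitem{CCS} F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set, {\it Math. Ann.} 383 (2022), 1179--1216.

\bibitem{Ch} A. Chambolle, A density result in two-dimensional linearized elasticity, and applications, {\it Arch. Ration. Mech. Anal.} 167 (2003), 211--233.

\bibitem{CCF} A. Chambolle, S. Conti, G. Francfort, Korn--Poincar\'e inequalities for functions with a small jump set, {\it Indiana Univ. Math. J.} 65 (2016), 1373--1399.

\bibitem{CC1} A. Chambolle, V. Crismale, A density result in $GSBD^p$ with applications to the approximation of brittle fracture energies, {\it Arch. Ration. Mech. Anal.} 232 (2019), 1329--1378.

\bibitem{CC2} A. Chambolle, V. Crismale, Compactness and lower semicontinuity in $GSBD$, {\it J. Eur. Math. Soc.} 23 (2021), 701--719.

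\bibitem{CC3} A. Chambolle, V. Crismale, A general compactness theorem in $G(S)BD$, {\it Indiana Univ. Math. J.} (2025).

\bibitem{CF} V. Crismale, M. Friedrich, Quasistatic evolution of cohesive-type fracture, arXiv:2607.02261.

\bibitem{DM} G. Dal Maso, Generalised functions of bounded deformation, {\it J. Eur. Math. Soc.} 15 (2013), 1943--1997.

\bibitem{DFT} G. Dal Maso, G.A. Francfort, R. Toader, Quasistatic crack growth in nonlinear elasticity, {\it Arch. Ration. Mech. Anal.} 176 (2005), 165--225.

\bibitem{DT} G. Dal Maso, R. Toader, A model for the quasi-static growth of brittle fractures: existence and approximation results, {\it Arch. Ration. Mech. Anal.} 162 (2002), 101--135.

\bibitem{Fe} H. Federer, {\it Geometric Measure Theory}, Springer, 1969.

\bibitem{FL} G.A. Francfort, C.J. Larsen, Existence and convergence for quasi-static evolution in brittle fracture, {\it Comm. Pure Appl. Math.} 56 (2003), 1465--1500.

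\bibitem{FM} G.A. Francfort, J.-J. Marigo, Revisiting brittle fracture as an energy minimization problem, {\it J. Mech. Phys. Solids} 46 (1998), 1319--1342.

\bibitem{Fr} M. Friedrich, A piecewise Korn inequality in $SBD$ and applications to embedding and density results, {\it SIAM J. Math. Anal.} 50 (2018), 3842--3918.

\bibitem{FS} M. Friedrich, F. Solombrino, Quasistatic crack growth in 2d-linearized elasticity, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 27--64.

\bibitem{FSS} M. Friedrich, P. Steinke, K. Stinson, Linearization of quasistatic fracture evolution in brittle materials, arXiv:2411.13446.

\bibitem{G} A. Giacomini, Size effects on quasistatic growth of fractures, arXiv:math/0401384.

\bibitem{GP} A. Giacomini, M. Ponsiglione, A $\Gamma$-convergence approach to stability of unilateral minimality properties in fracture mechanics and applications, {\it Arch. Ration. Mech. Anal.} 180 (2006), 399--447.

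\end{thebibliography}

\end{document}
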